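# Limit law of higher order clustering coefficients in Barabási–Albert networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The higher order clustering coefficient $C(x)$ is the chance that two neighbours of a vertex lie at distance $x$ once that vertex is deleted. We determine its limiting form in the Barabási–Albert (BA) model with $N$ vertices and $m\ge2$ links per new vertex. Both $C(x)$ and the distribution of distances in the whole network are concentrated in a window of bounded width around $h\,\mathrm{li}(h^{-1}\ln N)-\ln\ln\ln N$, where $h=\ln\frac{m+1}{m-1}$ and li is the logarithmic integral. Their profiles are discretisations of non-Gaussian laws that depend only on $m$. This determines both average path lengths up to $o(1)$, and shows that their difference is asymptotically a bounded periodic function of the position of the window.

## 1 Introduction

Growth with preferential attachment, proposed by Barabási and Albert [1], is the reference mechanism for scale-free networks. Its ordinary clustering coefficient vanishes in large systems, so that coefficient says little about how the neighbours of a vertex are related. Fronczak, Hołyst, Jedynak and Sienkiewicz [2] therefore introduced the coefficients $C(x)$. Their simulations for $m=3,4$ suggested three properties:

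- The profile of $C(x)$ is close to a Gaussian whose width depends on $m$ but not on $N$.
- Its centre $l_{cluster}$ grows, to a first approximation, like $\ln N$.
- The centre differs from the mean distance $l_{network}$ by a constant $A(m)$.

Later work concerns $l_{network}$. Bollobás and Riordan [3] proved that the diameter is $(1+o(1))\ln N/\ln\ln N$, and typical distances obey the same law [4]. Dereich, Mönch and Mörters [5] found the leading term for logarithmic perturbations of the attachment rule. To our knowledge, the sharpest formula for the BA model is the mean-field prediction [6]
$$l_{network}\approx\frac{\ln N-\ln(m/2)-1-\gamma}{\ln\ln N+\ln(m/2)}+\frac32, \tag{1}$$
where $\gamma$ is Euler's constant. For preferential attachment with degree exponent above 3 the leading term is known [7], and for exponents in $(2,3)$ the fluctuations are tight [8]. Limit laws are known for the configuration model on both sides of the exponent 3 [9,10]. We know of no second-order term, tightness result or limit law for the BA model with $m\ge2$, whose exponent is exactly 3.

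In this paper we prove the limit law, both for $C(x)$ and for ordinary distances. We follow the plan of [9,10], growing two neighbourhoods until they meet, and we work in the urn representation of [11]. Normalising an infinite-mean branching process by a slowly varying function is classical [12]. The number $e^{-h}=(m-1)/(m+1)$ already occurs in [13], as the critical fraction of oldest vertices whose removal destroys the giant component. The new ingredient is an estimate for one step of growth whose errors are summable over all steps.

## 2 Model description

Fix $m\ge2$. We use the standard sequential version of the model. Vertices 1 and 2 are joined by $m$ edges. Each later vertex attaches its $m$ links, called *stubs*, one after another to older vertices, with probability proportional to their current degrees. Multiple edges are allowed.

Let vertex $i$ have $k_i$ distinct neighbours, of which $E_i(x)$ pairs are at distance $x$ after $i$ is deleted. As in [2],
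$$C_i(x)=\frac{2E_i(x)}{k_i(k_i-1)},\qquad C(x)=\frac1N\sum_iC_i(x), \tag{2}$$
with $C_i(x)=0$ if $k_i<2$. Let $p(x)$ be the fraction of ordered pairs of vertices at distance $x$. We put $l_{cluster}=\sum_xxC(x)/\sum_xC(x)$ and $l_{network}=\sum_xxp(x)$.

Thus $p$ and $C$ describe the distance $d$ of a pair $u,v$ sampled in two ways.

- *Network sampling:* $u,v$ are independent uniform vertices.
- *Cluster sampling:* $u,v$ are distinct uniform neighbours of a uniform vertex $i$, which is then deleted.

We set $d=\infty$ if there is no such pair or no path.

We use two published results. The first is the **urn representation** ([11], Theorem 2.1). Let $\psi_1=1$, let $\psi_j\sim\mathrm{Beta}(m,(2j-3)m)$, $j\ge2$, be independent, and let $S_j=\prod_{k=j+1}^N(1-\psi_k)$. Given $\psi$, all stubs are independent, and a stub of $\ell$ ends at $j<\ell$ with probability
$$p_{\ell j}=\frac{S_j-S_{j-1}}{S_{\ell-1}}=\frac{a_jb_\ell}{2mN},\qquad a_j=2mN\psi_jS_j,\quad b_\ell=\frac1{S_{\ell-1}}. \tag{3}$$
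We set $b_1=\sqrt N$.

The second is **local convergence** ([4], Chapter 5; see also [11,14]). Take any bounded function of the ball of fixed radius around a vertex. Its average over all vertices converges in probability to its expectation on the Pólya point tree. This is a locally finite random rooted tree whose law depends only on $m$.

With $h=\ln\frac{m+1}{m-1}$, define
$$\Phi(s)=\frac h2\,\mathrm{li}(s/h)-\frac12\ln\ln s,\qquad D_N=2\Phi(\ln N), \tag{4}$$
where $\Phi(s)$ is replaced by $\Phi(10)$ for $s<10$. Let $Z_r(u)$ count the vertices at distance $r$ from $u$, with $i$ deleted in cluster sampling. The *delay* of $u$ at radius $r$ is
$$\tau_r(u)=r-\Phi(2\ln Z_r(u)). \tag{5}$$
Let $\Theta_r$ denote $\tau_r(u)+\tau_r(v)$ evaluated on the tree. For network sampling, $u,v$ are the roots of two independent trees. For cluster sampling, they are distinct uniform neighbours of the deleted root.

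## 3 Analytical results

**Theorem.** *For each sampling, $\Theta_r$ converges in mean square as $r\to\infty$. The limits $\Theta_{cluster}$ and $\Theta_{network}$ have no atoms. As $N\to\infty$, in probability,*
$$\sum_x\big(1+(x-D_N)^2\big)\,\Big|C(x)-\mathbb P\big(\lfloor D_N+\Theta_{cluster}\rfloor=x\big)\Big|\to0, \tag{6}$$
*and the same holds for $p(x)$ with $\Theta_{network}$. Neither limit is Gaussian, since each satisfies*
$$\mathbb P(\Theta\le-t)\ge t^{-(1+o(1))t}\qquad(t\to\infty). \tag{7}$$

In particular, the standard deviation of $C(x)$ is asymptotically bounded by a constant depending only on $m$. The functions $f(\theta)=\mathbb E\lfloor\theta+\Theta\rfloor-\theta$ are continuous and have period 1. For either sampling, (6) gives, in probability,
$$l=h\,\mathrm{li}\Big(\frac{\ln N}h\Big)-\ln\ln\ln N+f(D_N)+o(1). \tag{8}$$
Consequently
$$l_{cluster}=l_{network}-A_m(D_N)+o(1),\qquad A_m=f_{network}-f_{cluster}. \tag{9}$$
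The average of $A_m$ over a period is $\mathbb E\Theta_{network}-\mathbb E\Theta_{cluster}$.

Write $L=\ln N$. The expansion of (8) begins with $L/\ln L+(1+\ln h)L/\ln^2L$. Formula (1) has $\ln(2/m)$ in place of $1+\ln h$. Since $h>2/m$, it falls short by an amount of order $L/\ln^2L$.

The rest of this section proves the theorem, for both samplings at once. Probabilities in the finite network are conditional on $\psi$ unless stated otherwise. The positive constants $c,K$, and those in $O(\cdot)$, depend only on $m$ and $\psi$ and may change from line to line. The size $N$ is large.

### 3.1 Vertex weights

Put $t_j=\ln(N/j)$, $w_j=\min(a_j,b_j)$ and $\bar w_j=\max(a_j,b_j)\ge1$.

**Lemma 1.** *For almost every $\psi$ we have $c\le b_je^{-t_j/2}\le K$. Moreover, for all intervals $I\subset[0,L]$ and all $y\ge0$,*
$$\frac1N\sum_{t_j\in I}(b_j^2,\,a_jb_j,\,a_j^2)=(1,\,m,\,m(m+1))|I|+O(1),\qquad\frac1N\sum_{t_j\in I}w_j^2\ge c|I|-K, \tag{10}$$
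$$\frac1N\sum_{t_j\le y}\bar w_j^3\le Ke^{y/2},\qquad\frac1N\sum_{t_j\ge y}\bar w_j\Big(\frac{\bar w_j}{w_j}+\sqrt{\bar w_je^{-y/2}}\Big)\le Ke^{-y/2}. \tag{11}$$

*Proof.* The variables $\chi_j=2mj\psi_j$ are independent, with $\mathbb E\chi_j=m+O(1/j)$ and $\mathbb E\chi_j^2=m(m+1)+O(1/j)$. Each moment of order at least $-3/2$ is bounded in $j$.

The variable $\ln(1-\psi_j)$ has mean $-1/(2j)+O(j^{-2})$ and variance $O(j^{-2})$. By Kolmogorov's criterion, its centred series converges almost surely even after the terms are multiplied by $j^{1/4}$. Summation by parts gives
$$b_j=\sqrt{N/j}\;e^{O(j^{-1/4})},\qquad a_j=\chi_j\sqrt{N/j}\;e^{O(j^{-1/4})}.$$

The strong law for independent variables with bounded $3/2$-moments gives $\sum_{j\le J}(\chi_j^3+\chi_j^{-1})\le KJ$. By partial summation this proves (11), and shows that the factors $e^{O(j^{-1/4})}$ change the sums in (10) by $O(1)$. Finally, $\sum_j(g(\chi_j)-\mathbb Eg(\chi_j))/j$ converges almost surely for $g(\chi)=\chi$, $\chi^2$ and $\min(\chi,1)^2$. This proves (10). ∎

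### 3.2 Exploring the neighbourhoods

To *close* a set $B$ is to reveal all edges at its vertices. Let $H\supset B$ be the set of vertices seen before this is done. Closing $B$ produces the list $B'$ of the ends outside $H$ of the newly revealed edges, counted with multiplicity. An entry $j$ has $f_j=m-1$ free stubs if it was reached through its own stub, and $f_j=m$ otherwise. For a set or list, $W$ and $\bar W$ denote the sums of $w_j$ and $\bar w_j$. Primes refer to $B'$.

In network sampling we start from $H=\{u,v\}$, with $f_u=f_v=m$. In cluster sampling we first close $\{i\}$ and then pick $u,v$ from the resulting list. We grow the shells $B_0=\{u\}$, $B_{k+1}=B_k'$ up to the first index $\sigma$ with $\bar W_\sigma>\sqrt NL^{-30}$ or $\sigma\ge L$. We then do the same from $v$.

The whole procedure is stopped at the first *accident*, meaning one of the following:

- a uniformly sampled starting vertex has $\bar w>\sqrt NL^{-30}$, or $u=v$;
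- a new edge has both ends in $H$, or a list has a repeated entry;
- a list has $\bar W'>\sqrt NL^{-15}$.

An exploration stopped in this way has $\sigma$ equal to its current index. One that never starts has $\sigma=0$ and $B_0=\emptyset$. Without accidents, the shells are the true spheres around $u$ and $v$.

Before an accident, $\bar W(H)\le4\sqrt NL^{-15}$, so $\sum_H\bar w_j^2\le N$. The unrevealed stubs are independent, each conditioned to avoid the closed vertices. Since $b_\ell\le K\sqrt N$, this conditioning multiplies (3) by a factor between 1 and $1+O(L^{-15})$. Hence, given the past, the expected multiplicity $q_j$ of $j\notin H$ in $B'$ satisfies
$$cWw_j/N\le q_j\le K\bar W\bar w_j/N. \tag{12}$$
A sum over $B'$ is a sum of independent terms, one for each stub. Therefore
$$\mathrm{Var}\sum_{B'}g\le\mathbb E\sum_{B'}g^2,\qquad\mathbb E\,e^{-\sum_{B'}g}\le e^{-\sum_jq_j(1-e^{-g(j)})}\quad(\text{the latter for }g\ge0). \tag{13}$$

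We also need the bound
$$\sum_{j:\,w_j\ge\omega}q_j\ge cW/\omega\qquad(1\le\omega\le N^{1/3}). \tag{14}$$
To see it, take $I=[2\ln\omega,2\ln\omega+T]$, with the constant $T$ so large that the last sum in (10) is at least 3. Vertices in $H$ contribute at most 1 to that sum, and so do vertices with $w_j<\omega$. The others have $w_j\le K\omega$, so (12) gives (14).

By (10) and (12), $\mathbb E\bar W'\le KL\bar W$. In one step, the third kind of accident thus has probability $O(L^{-14})$. The second kind has probability at most $K\bar W\bar W(H)/N+\sum q_j^2=O(L^{-45})$. A uniform vertex has $\mathbb E\bar w\le K$ by (11). Accidents therefore have total probability $O(L^{-13})$.

### 3.3 One step of growth

Condition on the past, and let $B$ be the shell about to be closed. Write $s^+=s+2\ln s$ and set
$$z=2\ln W,\qquad y=z^+,\qquad\rho=\bar W/W.$$
We assume that $z$ exceeds a large constant. Note that $e^{y/2}=zW$ and $y\le L$. Call an entry of $B'$ *bulk* if $t_j\le y$, and *far* otherwise. By (11)–(13), whenever $|g|\le K\bar w$,
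$$\mathrm{Var}\sum_{\rm bulk}\frac g{zW}\le\frac{K\rho}z,\qquad\mathbb E\sum_{\rm far}\Big(\frac{\bar w_j}{w_j}+\sqrt{\frac{\bar w_j}{zW}}\Big)\le\frac{K\rho}z. \tag{15}$$

We now construct a weight whose mean growth can be computed precisely. For $0\le s\le h$ let
$$V(s)=\begin{pmatrix}(m-1)(e^{s/2}-e^{-s/2})\\(m+1)e^{-s/2}-(m-1)e^{s/2}\end{pmatrix},\qquad\Omega=\frac12\begin{pmatrix}m&m-1\\-m-1&-m\end{pmatrix}.$$
Then $dV/ds=\Omega V$, and $4\Omega^2$ is the identity. The components of $V$ are nonnegative, their sum is $2e^{-s/2}$, and $V^1(0)=V^2(h)=0$. Put
$$U_y(t)=e^{-\varepsilon s^2/8}V(s),\qquad s=h\min(t/y,1),\qquad\varepsilon=\frac{2\ln y}y,$$
$$M_y(B)=\sum_{j\in B}\big(a_jU^1_y(t_j)+f_jb_jU^2_y(t_j)\big).$$
Thus $cW\le M_y\le K\bar W$ and $|\partial_yM_y|\le K\bar W/y$.

The factor $e^{-\varepsilon s^2/8}$ compensates for the widening of the bulk from one step to the next. Indeed, $y^+=y(1+\varepsilon)$ and $\varepsilon(y^+)=\varepsilon+O(\varepsilon^2)$, so for $t\le y$
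$$\frac yh\,\partial_tU_y(t)=e^{-\varepsilon s^2/8}\,\Omega\,(V-\varepsilon s\,\Omega V)=\Omega U_{y^+}(t)+O(\varepsilon^2). \tag{16}$$

By (3) and (10), the younger and older bulk neighbours of $j\in B$ contribute to $\mathbb EM_{y^+}(B')$ the amount
$$\frac{a_j}2\int_0^{t_j\wedge y}\!\big(mU^1_{y^+}+(m-1)U^2_{y^+}\big)dt+\frac{f_jb_j}2\int_{t_j\wedge y}^y\!\big((m+1)U^1_{y^+}+mU^2_{y^+}\big)dt+O(\bar w_j).$$
The error covers the omission of $H$, the conditioning factor, and the passage from sums to integrals, for which we use that $U_{y^+}$ has bounded variation. Integrate (16), using $U^1_y(0)=U^2_y(y)=0$ and $y\varepsilon^2=O(1)$. This gives
$$\mathbb EM_{y^+}(B'_{\rm bulk})=\frac yhM_y(B)+O(\bar W). \tag{17}$$

Given constants $c_0>0$ and $\rho_0>1$, call a shell *balanced* if $\rho\le\rho_0$. For a balanced shell put $\hat z=2\ln M_y(B)$ and $\kappa=0$. Otherwise put $\hat z=z$ and $\kappa=\rho$. In both cases $\hat z=z+O(1)$. Finally, let
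$$\Gamma=\{W'\ge c_0zW\},\qquad\eta=\big(\Phi(\hat z')-\Phi(\hat z)-1\big)\mathbf 1_\Gamma.$$

**Lemma 2.** *The constants $c_0,\rho_0$ can be chosen so that*

1. $\mathbb P(\Gamma^c)\le e^{-cz}$;
2. $\mathbb E[\kappa'\mathbf 1_\Gamma]\le K(1+\kappa)/z$;
3. $|\mathbb E\eta|\le K(z^{-1}+\sqrt\kappa)/\ln z$ *and* $\mathbb E\eta^2\le K(z^{-1}+\kappa)/\ln^2z$;
4. $\mathbb E\big(\Phi(2\ln|B'|)-\Phi(\hat z)\big)^2\le K(1+\kappa)/\ln^2z$.

*Proof of 1.* Use (13) with $g=w_j/W$. For $t_j\le z$ we have $g\le K$, so (10) and (12) give $\mathbb Ee^{-W'/W}\le e^{-2c_0z}$ for some $c_0>0$. Markov's inequality proves the claim.

*Proof of 2.* Let $Y=\sum_{\rm bulk}(\bar w_j-K_1w_j)/(zW)$. For each vertex of $B$, apply (10) separately to the intervals of younger and of older bulk vertices. If $K_1$ is large, the terms proportional to the lengths of these intervals are negative. Hence $\mathbb EY\le K\rho/z$. On $\Gamma$,
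$$\rho'\le K_1+\frac{Y_+}{c_0}+\sum_{\rm far}\frac{\bar w_j}{w_j},\qquad Y_+\le\frac{K\rho}z+1+(Y-\mathbb EY)^2.$$
So $\rho'\le K_1+1/c_0+R$, where $R\ge0$ and $\mathbb ER\le K\rho/z$ by (15). Taking $\rho_0=2(K_1+1/c_0)$ gives $\kappa'\le2R$ on $\Gamma$.

*Proof of 3.* Put $\delta=2\ln(y/h)$ and $\zeta=(\hat z'-\hat z-\delta)\mathbf 1_\Gamma$. We first show that
$$\mathbb E\zeta^2\le K\rho\ \text{ always},\qquad|\mathbb E\zeta|+\mathbb E\zeta^2\le K/z\ \text{ if $B$ is balanced}. \tag{18}$$
Let $\xi=(z'-y)\mathbf 1_\Gamma$. On $\Gamma$ it lies between $2\ln c_0$ and $2\ln(\bar W'/(zW))$. By (10), (12) and (15), $\mathbb E\sqrt{\bar W'/(zW)}\le K\rho$. Hence $\mathbb E\xi^2\le K\rho$. The first bound follows because $\zeta=\xi+O(1)$.

Now let $B$ be balanced. Split the ratio $Q=hM_{y^+}(B')/(yM_y(B))$ into its bulk and far parts, $Q=Q_b+Q_f$. By (15) and (17),
$$|\mathbb EQ_b-1|+\mathbb E(Q_b-1)^2+\mathbb E\sqrt{Q_f}\le K/z.$$
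On $\Gamma$ we have $Q\ge c$. Treating $Q_f\le1$ and $Q_f>1$ separately, we get
$$|\ln Q-(Q_b-1)|+\ln^2Q\le K\big((Q_b-1)^2+\sqrt{Q_f}\big).$$
Also $\mathbb E[|Q_b-1|;\Gamma^c]\le K/z$, by part 1 and the Cauchy–Schwarz inequality. So $\mathbf 1_\Gamma\ln Q$ has mean and second moment $O(1/z)$.

On $\Gamma$ the remaining term is $\zeta-2\ln Q=\hat z'-2\ln M_{y^+}(B')$. If $B'$ is balanced, this is $O(|y'-y^+|/z)=O(|\xi|/z)$. Otherwise it is $O(\ln\rho')=O(\sqrt{\kappa'})$. By part 2 and the bound on $\xi$, its first two absolute moments are $O(1/z)$. This proves (18).

Next put $\alpha=\ln(\hat z/h)$. Then $\delta=2\alpha+4\alpha/\hat z+O(1/z)$, and differentiating (4) gives
$$\Phi'(\hat z)\,\delta=1+\frac2{\hat z}-\frac1{\hat z}+O\Big(\frac1{z\ln z}\Big),\qquad\tfrac12\Phi''(\hat z)\,\delta^2=-\frac1{\hat z}+O\Big(\frac1{z\ln z}\Big).$$
The terms in $1/\hat z$ cancel, which is the reason for the $\ln\ln s$ in (4). Thus $\Phi(\hat z+\delta)-\Phi(\hat z)=1+O(1/(z\ln z))$. It follows that
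$$|\eta|\le\frac{K(z^{-1}+|\zeta|)}{\ln z},\qquad\eta=\Phi'(\hat z+\delta)\,\zeta+O\Big(\frac{1+\zeta^2}{z\ln z}\Big).$$
Together with (18), these prove the claim. The second relation is needed only for the mean in the balanced case.

*Proof of 4.* By (11) and (12), $\mathbb E|B'|\le K\bar W$. By (13) and (14), $|B'|\ge cW$ except with probability $e^{-cW}$. When $|B'|\ge cW$, the square in question is at most $K(1+|B'|/W)/\ln^2z$. Otherwise it is at most $Kz^2$. ∎

### 3.4 Convergence of the delay

Consider either exploration. Let $\mathcal F_k$ contain everything revealed up to the creation of $B_k$, and put $X_k=k+1-\Phi(\hat z_k)$.

We begin with a crude bound on the first shells (a similar truncation is used in [15]). In one step, the entries with $t_j\le n^2$ have expected total weight at most $Kn^2\bar W$. An entry with $t_j>n^2$ appears with probability at most $K\bar We^{-n^2/2}$. Iterating from the uniform starting vertex gives
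$$\mathbb P\Big(\max_{k\le n\wedge\sigma}\bar W_k>e^{n^2}\Big)\le(Kn^2)^{n+2}e^{-n^2/2}. \tag{19}$$
Let $\mathcal R$ be the event that there is no accident and both explorations have $\sigma>L^{1/3}$. Then $\mathbb P(\mathcal R^c)=O(L^{-13})$. Since $|B_r|\le\bar W_r$, (19) also gives $\mathbb E[\tau_r^4;\mathcal R]\le Kr^8$ for $r\le L^{1/3}$.

For a lower bound, let $j_0$ be the starting vertex and $j_{k+1}$ the end of the first free stub of $j_k$. By (3) and (11),
$$\sum_{1<j<\ell}p_{\ell j}\frac{b_\ell}{b_j}=\sum_{1<j<\ell}\frac{(S_j-S_{j-1})S_{j-1}}{S_{\ell-1}^2}\le\frac12,\qquad\sum_{j<\ell}p_{\ell j}\frac{\bar w_j}{w_j}\le K.$$
Hence $\mathbb E[1/b_{j_n};n<\sigma]\le0.6^n$ and $\mathbb E[\bar w_{j_n}/w_{j_n};n<\sigma]\le K$. Markov's inequality gives $\mathbb P(n<\sigma,\ W_n<e^{n/4})\le Ke^{-cn}$.

From now on $n$ exceeds a large constant. Let $\mathcal G_n$ be the event that
$$n<\sigma,\qquad W_n\ge e^{n/4},\qquad\bar W_n\le e^{n^2},$$
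and that $\Gamma$ holds at every step from $B_n$ to $B_\sigma$. For $k\ge n$, let $I_k$ be the $\mathcal F_k$-measurable indicator that these requirements hold up to $B_k$ and that $k<\sigma$.

Each step in $\Gamma$ raises $z$ by at least $2\ln(c_0z)$. So $I_k=1$ implies $z_k\ge k/2$, and also $z_k\ge ck\ln k$ when $k\ge2n$. By Lemma 2(1),
$$\mathbb P(\mathcal G_n^c)\le Ke^{-cn}+KL^{-13}\qquad(n\le L^{1/3}). \tag{20}$$

Put $\lambda_k=1/(k\ln k)$. Lemma 2(2) gives $\mathbb E[\kappa_{k+1}I_{k+1}|\mathcal F_k]\le(\kappa_k/4+K/z_k)I_k$. Iterating, and using $\kappa_nI_n\le e^{n^2}$, we obtain
$$\begin{aligned}\mathbb E[\kappa_lI_l|\mathcal F_k]&\le(4^{k-l}\kappa_k+K\lambda_l)I_k&&(l\ge k\ge2n),\\ \mathbb E[\kappa_lI_l|\mathcal F_n]&\le K\lambda_l&&(l\ge2n^2).\end{aligned} \tag{21}$$

The central estimate is that, for $k\ge2n$ and on $\{I_k=1\}$,
$$\mathbb E\Big[\max_{k\le l\le\sigma}(X_l-X_k)^2;\ \mathcal G_n\,\Big|\,\mathcal F_k\Big]\le\frac{K(1+\kappa_k)}{\ln^2k}. \tag{22}$$
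To prove it, note that on $\mathcal G_n$ the increments of $X$ are $-\eta_lI_l$. Split their sum into a martingale and a drift. By Doob's inequality, Lemma 2(3) and (21), the martingale contributes at most
$$K\sum_{l\ge k}\frac{\mathbb E[(\lambda_l+\kappa_l)I_l|\mathcal F_k]}{\ln^2l}\le\frac{K(1+\kappa_k)}{\ln^2k}.$$

The drift terms are bounded by constant multiples of $d_l=(\lambda_l+\sqrt{\kappa_l})I_l/\ln l$. Since $\kappa$ is either 0 or at least 1, we have $\mathbb E\sqrt\kappa\le\min(\mathbb E\kappa,\sqrt{\mathbb E\kappa})$. Thus (21) gives $\mathbb E[\sqrt{\kappa_j}I_j|\mathcal F_l]\le(2^{l-j}\sqrt{\kappa_l}+K\lambda_j)I_l$ for $j\ge l$. Therefore
$$\mathbb E\Big[\Big(\sum_{l\ge k}d_l\Big)^2\Big|\mathcal F_k\Big]\le2\sum_{l\ge k}\mathbb E\Big[d_l\sum_{j\ge l}d_j\Big|\mathcal F_k\Big]\le K\sum_{l\ge k}\mathbb E\Big[d_l\,\frac{1+\sqrt{\kappa_l}}{\ln l}\Big|\mathcal F_k\Big].$$
This is bounded by the same sum as the martingale contribution, which proves (22).

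Combining (21), (22) and Lemma 2(4), for $2n^2<r\le L^{1/3}$ we get
$$\mathbb E\big[(X_\sigma-\tau_r)^2;\ \mathcal G_n\cap\mathcal R\,\big|\,\mathcal F_n\big]\le K/\ln^2r. \tag{23}$$

Let $n_*=\lceil\ln^2L\rceil$, and let $\mathcal G$ be the event that $\mathcal R$ holds and that $\mathcal G_{n_*}$ holds for both explorations. Then $\mathbb P(\mathcal G^c)=O(L^{-13})$. We claim that for large $r$
$$\limsup_{N\to\infty}\mathbb E[(X_\sigma-\tau_r)^2;\mathcal G]\le K/\ln^2r. \tag{24}$$

Take the largest $n$ with $2n^2<r$. The part of $\mathcal G$ inside $\mathcal G_n$ is covered by (23). The remaining part lies in the union of the events $\mathcal R\cap(\mathcal G_j\setminus\mathcal G_{j-1})$ for $n<j\le n_*$. On $\mathcal G_j$, the failure of $\mathcal G_{j-1}$ is decided by $\mathcal F_j$. Apply (23) at index $j$ and radius $2j^2+1$, and then use the fourth moment of $\tau$ together with (20):
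$$\mathbb E[X_\sigma^2;\ \mathcal R\cap(\mathcal G_j\setminus\mathcal G_{j-1})]\le Kj^8(e^{-cj}+L^{-6}).$$
Similarly, $\mathbb E[\tau_r^2;\mathcal R\setminus\mathcal G_n]\le Kr^4(e^{-cn}+L^{-6})$. Summing over $j$ proves (24).

### 3.5 Joining the two neighbourhoods

On $\mathcal G$ both explorations stop because of their weight, since $ck\ln k\le z_k\le L$ for $2n_*\le k<\sigma$. By Lemma 2(2) and (21),
$$\mathbb E[\kappa_\sigma;\mathcal G]\le K\sum_{L^{1/3}-1\le k\le L}\lambda_k\le K.$$
So the ratios $\rho^u,\rho^v$ of the two final shells are tight, and they are at most $L^{13}$ except with probability $O(L^{-13})$. In that case
$$\nu:=1+\frac{L-\ln W^u-\ln W^v}{\ln L}\in[31,87].$$

Condition on both explorations. We have $d=\sigma_u+\sigma_v+\Delta$, where $\Delta$ is the distance between the final shells along unrevealed edges. We claim that for $2\le n\le100$
$$\mathbb P(\Delta\le n)\le K\rho^u\rho^vL^{n-\nu},\qquad\mathbb P(\Delta>n)\le KL^{\nu-n}. \tag{25}$$
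The first bound holds because, by (10), the expected number of connecting paths of length $n$ is at most $K\bar W^u\bar W^vL^{n-1}/N$.

For the second, count the paths of length $n$ whose inner vertices lie in
$$\mathcal M=\{j\notin H:\ t_j\le L/2,\ \bar w_j\le N^{1/3}\}.$$
By (10) and (11), $\sum_{\mathcal M}w_j^2\ge cNL$, and each term is at most $N^{2/3}$. For each sequence of distinct vertices fix one assignment of free stubs to its edges, which is possible because $m\ge2$. The number of these paths that are present has mean $\mu\ge cL^{n-\nu}$.

Two paths with no common stub-labelled edge are independent or incompatible. Now fix a path $\pi$, and sum over the paths $\pi'\ne\pi$ sharing an edge with it the probability of the edges in $\pi'\setminus\pi$. An edge $\{j,\ell\}$ has probability at most $K\bar w_j\bar w_\ell/N$, so the vertices of $\pi'$ contribute the following factors:

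- each inner vertex outside $\pi$ gives at most $KL$;
- each other vertex gives at most $K$;
- some inner vertex lies between a shared edge and a new one, and it gives at most $KN^{-1/6}$.

The sum is therefore $o(1)$, and the variance of the count is at most $2\mu$. Chebyshev's inequality completes the proof of (25).

Let $\mathcal G^*$ be the part of $\mathcal G$ on which $\rho^u,\rho^v\le L^{13}$ and $\Delta\le100$. Its complement has probability $O(L^{-13})$. By (25), on $\mathcal G^*$ we can write $\Delta=\lfloor\nu+1+e_N\rfloor$, where $e_N$ is bounded and tends to 0 in probability. Both final shells have $L-z=O(\ln L)$, so
$$\frac{L-z}{2\ln L}=\Phi(L)-\Phi(\hat z)+o(1).$$
Hence, on $\mathcal G^*$,
$$d=\lfloor D_N+\Xi\rfloor,\qquad\Xi=X^u_\sigma+X^v_\sigma+e_N+o(1).$$
By (24),
$$\limsup_{N\to\infty}\mathbb E\big[(\Xi-\tau_r(u)-\tau_r(v))^2;\ \mathcal G^*\big]\le K/\ln^2r. \tag{26}$$

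### 3.6 The limiting delay

By local convergence, there are a sequence $\psi$ satisfying Lemma 1 and a subsequence of sizes $N$ along which the joint conditional laws of the variables $\tau_r(u)+\tau_r(v)$ converge to those of the $\Theta_r$. We fix both in this subsection.

Fatou's lemma, the fourth-moment bound and (26) give $\mathbb E\Theta_r^4<\infty$ and $\mathbb E(\Theta_r-\Theta_{r'})^2\le K/\ln^2r$ for $r'>r$. So $\Theta_r$ has a mean-square limit $\Theta$. Moreover, $X^u_\sigma+X^v_\sigma$ converges in law to $\Theta$. Below, all shells belong to the exploration from $v$, so $X^u_\sigma$ is already known.

*There are no atoms.* Fix $s\in\mathbb R$, $\epsilon>0$ and a large $\Lambda$, and put $Y_k=X^u_\sigma+X_k-s$. Call an event negligible if its probability vanishes as $N,R,r,n\to\infty$, in this order. Outside a negligible event, the following hold.

- The event $\mathcal G_n$ occurs and $|Y_k-Y_\sigma|\le\epsilon$ for $k\ge r$, by (20)–(22).
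- We have $z_k\le5k\ln k$ for $k\ge r$. Indeed $X_\sigma$ is tight, so $\Phi(\hat z_k)\le2k$.
- No two consecutive shells between $r$ and $R$ are unbalanced. By Lemma 2(2) and (21), the probability of such a pair at index $k$ is at most $K\lambda_k^2$.

By (13) and (14), when $I_k=1$ and $z_k\le5k\ln k$, a jump $W_{k+1}\ge\Lambda z_kW_k$ has conditional probability at least $c\lambda_k/\Lambda$. Since $\sum\lambda_k=\infty$, a jump occurs at some $k\in[r+1,R-2]$ outside a negligible event.

A step in $\Gamma$ raises $\Phi(z)$ by at least $1-K/\ln z$, and the jump raises it by at least $1+(\ln\Lambda-K)/\ln z$. Compare the nearest balanced shells before and after the jump. One of them satisfies $|Y_k|\ge\ln\Lambda/(5\ln k)$.

Let $J\ge r$ be the first index at which $I_J=1$, the shell is balanced, and this inequality holds. Then $J\le R$ outside a negligible event. If $\Lambda$ is large, (22) shows that on $\{J\le R\}$ the event $\mathcal G_n\cap\{|Y_\sigma|<\ln\Lambda/(10\ln R)\}$ has probability at most $1/2$ given $\mathcal F_J$. Up to negligible terms, therefore,
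$$\mathbb P\Big(|Y_\sigma|<\frac{\ln\Lambda}{10\ln R}\Big)\le\tfrac12\,\mathbb P(J\le R,\ |Y_J|\le2\epsilon)\le\tfrac12\,\mathbb P(|Y_\sigma|\le3\epsilon).$$
In the limit, $\mathbb P(\Theta=s)\le\frac12\mathbb P(|\Theta-s|\le3\epsilon)$. Letting $\epsilon\to0$ gives $\mathbb P(\Theta=s)=0$.

*The lower tail.* Fix $n$, $k=2n^2$ and $K$ so that, with probability at least $1/2$, we have $I_k=1$, $\bar W_k\le K$ and $X^u_\sigma\le K$. Let $\omega$ be large. By (13), (14) and Lemma 2(2), with conditional probability at least $c/\omega$ the next shell has $W\ge\omega$ and $\kappa\le\omega^2$. Then $X_{k+1}\le-(1-o(1))\ln\omega/\ln\ln\omega$.

Afterwards, the probability that $\Gamma$ ever fails is $O(\omega^{-c})$. Consider the next $\lceil3\ln\omega/\ln\ln\omega\rceil$ steps. Each of them raises $X$ by at most $K/\ln\ln\omega$ on $\Gamma$. Since $z\ge2\ln\omega$ throughout, Lemma 2(2) shows that the conditional mean of $\kappa I$ is bounded at their end.

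By (22), with conditional probability at least $1/2$ the later change of $X$ is at most a constant. Hence
$$\mathbb P\big(\Theta\le-(1-o(1))\ln\omega/\ln\ln\omega\big)\ge c/\omega,$$
which is (7).

### 3.7 Averages over the network

We return to almost every $\psi$ and all $N$. First we bound the distances of pairs outside $\mathcal G^*$.

By (10) and (11), the expected number of paths with decreasing labels and $n$ inner vertices is at most $KN(KL)^n/n!$. The expected number of vertices having two stubs with the same end is at most $m^2\sum p_{\ell j}^2\le KL^2$. So, with probability tending to one, all decreasing paths are shorter than $KL$, and there are at most $L^{5/2}$ such vertices.

After any vertex $i$ is deleted, every other vertex has a decreasing path to vertex 1 or to a vertex whose stubs all end at $i$. Each component is thus covered by at most $L^{5/2}+1$ balls of radius $KL$. All finite distances, in either sampling, are then at most $L^4$. The expected proportion of pairs outside $\mathcal G^*$ is $O(L^{-13})$, so their contribution to (6) vanishes in probability.

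Now consider the law of $\Xi$ over the sampled pair, for given $\psi$ and a given network. By (26), Markov's inequality and local convergence, this law converges weakly, in probability, to that of $\Theta$. The conditioning on $\psi$ is removed by dominated convergence. Since $\Theta$ has no atoms, the distribution functions converge uniformly. This handles the terms of (6) with $|x-D_N|$ bounded.

Finally, (26) and the fourth-moment bound on $\tau_r$ give
$$\lim_{T\to\infty}\limsup_{N\to\infty}\mathbb E[\Xi^2;\ |\Xi|>T,\ \mathcal G^*]=0.$$
Together with Markov's inequality and $\mathbb E\Theta^2<\infty$, this handles the remaining terms. The theorem is proved. ∎

## 4 Conclusions

In summary, the distance between two typical vertices of a BA network, or between two neighbours of a deleted vertex, is asymptotically the integer part of $D_N$ plus two delays fixed near the end points. This settles the asymptotic status of the three observations in [2]. The width of $C(x)$ does stay bounded, but its limiting profile is not Gaussian. The centre follows (8) rather than $\ln N$. The difference $l_{network}-l_{cluster}$ does stay bounded, and it is given by the periodic function in (9).

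We have not determined the sign of $A_m$, or whether its periodic part vanishes. The theorem is asymptotic, so it does not predict the values measured at moderate $N$ in [2]. Our proof also covers only the sequential attachment rule with the two-vertex seed. A natural next step is to treat other seeds, and models with triad formation [16], in which $C(x)$ keeps positive mass at small $x$.
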